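\documentclass{article}
\usepackage{amsmath,amssymb}
\title{The sizes and chromatic numbers of graphs\\
with slowly growing finite chromatic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\chr{{\rm Chr}}
\newcommand\cont{2^{\aleph_0}}
\newcommand\KK{{\cal K}}
\newcommand\CC{{\cal C}}
\newcommand\eop{\hfill$\Box$\par\medskip}
\newcommand\stmt[2]{\par\medskip\noindent{\bf #1.} {\em #2}\par\medskip}
\newcommand\pf{\noindent{\bf Proof.} }

\begin{document}
\maketitle

\begin{abstract}
Call a graph $f$-slow if its subgraphs on at most $f(r)$ vertices are
$r$-colorable ($r\geq 2$). In ZFC, for every $f:\omega\to\omega$ and every
uncountable $\kappa\leq\cont$ there is an $f$-slow graph of chromatic number
$\kappa$ and size $\max(\kappa,\aleph_2)$. Neither bound can be improved in
ZFC. In particular, the existence, for all $f$, of $f$-slow graphs of size and
chromatic number $\aleph_1$ is independent: CH implies it and PFA refutes it.
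This answers a question of Lambie-Hanson. Taylor's conjecture is false in ZFC,
with a counterexample of size at most $\aleph_2$, but it consistently holds
for all graphs of size $\aleph_1$.
\end{abstract}

\section{Introduction}

By the theorem of de Bruijn and Erd\H os, a graph is $r$-colorable
($r<\omega$) as soon as all its finite subgraphs are. So the finite subgraphs
of an uncountably chromatic graph have unbounded chromatic numbers, and
Erd\H os, Hajnal, and Szemer\'edi \cite{ehsz} asked how slowly these can grow.
For $f:\omega\to\omega$ we call a graph {\em $f$-slow} if for each $r\geq 2$
all its subgraphs with at most $f(r)$ vertices are $r$-colorable.

Komj\'ath and Shelah \cite{ks05} forced a model in which for every $f$ there
is an $f$-slow graph of size and chromatic number $\aleph_1$, and they raised
the possibility of a ZFC proof. Lambie-Hanson \cite{lh} obtained the same
conclusion from $\diamondsuit$, and in ZFC he constructed $f$-slow graphs of
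chromatic number $\aleph_1$ and size $2^{\aleph_1}$. He asked whether size
$\aleph_1$ can be reached in ZFC, and whether the chromatic number can be made
arbitrarily large. Lambie-Hanson and Uhrik \cite{lhu} isolated a guessing
principle behind such constructions and showed that the Proper Forcing Axiom
(PFA) refutes it. This, in itself, does not exclude the graphs.

Here we determine the sizes and chromatic numbers that ZFC can provide. For
every $f$ and every $\kappa$ with $\aleph_2\leq\kappa\leq\cont$ there is an
$f$-slow graph of size and chromatic number $\kappa$. Chromatic number
$\aleph_1$ can be had on $\aleph_2$ vertices, and on $\aleph_1$ vertices if
either CH or club guessing holds (Theorem 1). In particular there is always an
$f$-slow graph of size and chromatic number $\cont$.

Our main result is that $\aleph_2$ cannot be lowered to $\aleph_1$. We
formulate a consequence of PFA which is consistent relative to ZFC alone. It
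implies that every graph of size and chromatic number $\aleph_1$ contains all
members of one of countably many explicit classes of finite graphs
(Theorem 2). Hence for one computable $f$ no such graph is $f$-slow, and the
statement forced in \cite{ks05} is independent (Theorem 3). A theorem of this
kind for size and chromatic number $\lambda^+$ was proved in \cite{ks96} under
the hypothesis $\lambda^{\aleph_0}=\lambda$, which excludes
$\lambda=\aleph_0$. Adding a Cohen real, we then get a model where for some
$f$ the uncountably chromatic $f$-slow graphs have exactly the sizes and
chromatic numbers guaranteed by Theorem 1 (Theorem 4).

Taylor's conjecture (see \cite{taylor}, \cite{ehs}, and \cite{hks} for a
recent account) says that for each uncountably chromatic graph $X$ there are
graphs of arbitrarily large chromatic number whose finite subgraphs all occur
in $X$. It was shown in \cite{ks05} to be consistently false. We show that it
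is false in ZFC, even for a graph of chromatic number $\cont$ (Theorem 5),
while its restriction to graphs of size $\aleph_1$ is consistent (Theorem 6).

Several tools are borrowed. The use of club guessing and of the quantifier
``for unboundedly many'' comes from \cite{ks05}. The idea of comparing
consecutive segments of ladders in Specker graphs, and of doing so on
$\omega_2$, is from \cite{lh}. We replace the tree of partial colorings used
there by a set of reals. The classes of Section 3, the forcing in Lemma 7, the
coding of finite sets in Theorem 2, and the class product in Theorem 6 are
variants of those in \cite{ks96}. What is new in Section 3 is the principle
$(*)$ and its use, through the finite witnesses of Lemma 8, in place of
$\lambda^{\aleph_0}=\lambda$.

\medskip
\noindent{\bf Notation.} A graph on $V$ is a set $X\subseteq[V]^2$. Its size
is $|V|$, and $\chr(X)$ is its chromatic number. A coloring is {\em good} if
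joined vertices get distinct colors. Subgraphs need not be induced. For sets
of ordinals, $u<u'$ means that each element of $u$ is below each element of
$u'$. A finite set $t$ of ordinals is enumerated as $t_0<t_1<\cdots$. A
{\em club} is a closed unbounded set. For distinct $b,c\in 2^\omega$,
$\Delta(b,c)$ is the first place where they differ. Finally,
$\mathfrak d\leq\cont$ is the least size of a family of functions in
$\omega^\omega$ such that each function is everywhere dominated by a member.

\section{Slow graphs in ZFC}

Let $\theta$ be an uncountable regular cardinal. Suppose that certain nonempty
bounded subsets of $\theta$ are called {\em blocks}, and that each
$\alpha<\theta$ includes fewer than $\theta$ of them. In this section the
blocks are the singletons; the general case is needed in Lemma 7. A
{\em string} is a finite sequence $u_0<\cdots<u_{k-1}$ of blocks. A set
$D\subseteq\theta$ {\em separates} it if for every $i<k$ there is
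$\delta\in D$ with
\[
 \sup(u_0\cup\cdots\cup u_{i-1})<\delta\leq\min(u_i).
\]

Let $A$ be a set of strings of length $k$. A string of length $k$ is
{\em rich} (for $A$) if it is in $A$. A shorter string $\sigma$ is rich if
there are blocks $u$ with arbitrarily large minimum such that
$\sigma^\frown u$ is rich. We call $A$ {\em large} if the empty string is
rich.

\stmt{Lemma 1}{(a) If $A$ is not large, then some club separates no member of
$A$.

(b) Let $A$, $A'$ be large sets of strings of length $k$, and prescribe a way
of merging two $k$-term sequences which keeps the order of each. Then there
are $\sigma\in A$ and $\sigma'\in A'$ which, merged in this way, form a
string.}

\pf (a) If $\sigma$ is shorter than $k$ and not rich, choose
$g(\sigma)<\theta$ such that $\sigma^\frown u$ is not rich when
$\min(u)>g(\sigma)$. There is a club $D$ such that $g(\sigma)<\delta$ whenever
$\delta\in D$ and the blocks of $\sigma$ are bounded below $\delta$. If $D$
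separates a string of length $k$, then by induction none of its initial
segments is rich, so it is not in $A$.

(b) Choose the $2k$ blocks in the prescribed order, each above all the earlier
ones, keeping both partial strings rich. \eop

A family $\CC$ of increasing $\omega$-sequences from $\theta$ is
{\em guessing} if for every club $D\subseteq\theta$ there is $x\in\CC$ such
that $D$ separates every finite initial segment of $x$. (For ladder systems on
$\omega_1$ this is a form of Kunen's interval hitting axiom.)

\stmt{Lemma 2}{(a) There is a guessing family of size $\theta$ if
$\theta\geq\omega_2$, and one of size at most $\mathfrak d$ if
$\theta=\omega_1$.

(b) If a guessing family is split into fewer than $\theta$ parts, then some
part is guessing.

(c) The initial segments of length $k$ of the members of a guessing family
form a large set.}

\pf (a) For regular $\theta\geq\omega_2$, Shelah's club guessing theorem
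\cite[Chapter III]{card} gives cofinal sets $C_\delta\subseteq\delta$ of type
$\omega$, for $\delta<\theta$ of cofinality $\omega$, such that every club
includes some $C_\delta$. These form a guessing family.

Let $\theta=\omega_1$. For each limit $\delta$ fix an increasing sequence
$(\delta_n)$ converging to it. Take the sequences
$(\delta_{g(0)},\delta_{g(g(0))},\dots)$, where $g$ runs through a dominating
family of functions with $g(n)>n$. Given a club $D$, let $\delta$ be a limit
point of $D$ and take $g$ so large that $D$ meets
$(\delta_n,\delta_{g(n)}]$ for all $n$. The corresponding sequence is as
required.

(b) Otherwise intersect the clubs that witness the failure of the parts.

(c) This follows from Lemma 1(a). \eop

The next lemma is a version of a result of Erd\H os and Hajnal on Specker
graphs \cite[Theorem 7.4]{eh}. For $\ell\geq1$ put $n(\ell)=2\ell(\ell+1)+1$.
If $x$, $y$ are increasing sequences of ordinals of length $n(\ell)$, write
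$x\to_\ell y$ when
\[
 x_{i+\ell}<y_i<x_{i+\ell+1}\qquad(0\leq i<n(\ell)-\ell-1).
\]
There is a way of merging two sequences that guarantees this relation.

\stmt{Lemma 3}{There is no sequence $z^0,z^1,\dots,z^d=z^0$ with $d\leq\ell$
odd such that for each $k<d$ either $z^k\to_\ell z^{k+1}$ or
$z^{k+1}\to_\ell z^k$.}

\pf Suppose there are $p$ steps of the first kind and $q$ of the second.
Reversing the sequence if necessary, we have $q>p$. Set $i_0=\ell(\ell+1)$.
Let $i_{k+1}=i_k-\ell-1$ at a step of the first kind and $i_{k+1}=i_k+\ell$ at
a step of the second kind. These indices lie between $0$ and $n(\ell)-2$, and
$z^{k+1}_{i_{k+1}}<z^k_{i_k}$ in both cases. Hence $z^0_{i_d}<z^0_{i_0}$,
although
\[
 i_d-i_0=q\ell-p(\ell+1)\geq\ell-p\geq0 .
\]
This is impossible, as $z^0$ is increasing. \eop

Now fix $f:\omega\to\omega$ and choose $1\leq\ell_0<\ell_1<\cdots$ with
$\ell_j\geq f(r)$ for all $r<2^{j+2}$. Call a graph on $V$ {\em layered} if
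there is a map $\beta:V\to2^\omega$ such that, for every $j$, the function
$v\mapsto\beta(v)|j$ is not constant on any odd circuit of length at most
$\ell_j$. Subgraphs and disjoint unions of layered graphs are layered.

\stmt{Lemma 4}{Layered graphs are $f$-slow.}

\pf Given $r\geq2$, let $2^{j+1}\leq r<2^{j+2}$. Split a set of at most
$f(r)\leq\ell_j$ vertices into $2^j$ parts according to $\beta(v)|j$. No part
contains an odd circuit, so $2^{j+1}$ colors suffice. \eop

Let $\kappa$ be uncountable with $\kappa\leq\theta$ and $\kappa\leq\cont$.
Take a guessing family $\CC$ on $\theta$ and a set $B\subseteq2^\omega$ of
size $\kappa$. Divide $\omega$ into intervals $I_0<I_1<\cdots$ with
$|I_j|=n(\ell_j)$. We define a graph $X$ on $\CC\times B$. Vertices with the
same second coordinate are not joined. If $b$ lexicographically precedes $c$,
then $(x,b)$ and $(y,c)$ are joined iff
\[
 x|I_j\to_{\ell_j}y|I_j\quad\mbox{for every }j\leq\Delta(b,c).
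\]

\stmt{Lemma 5}{$X$ is layered and $\chr(X)=\kappa$.}

\pf Put $\beta(x,b)=b$. If $b|j$ is constant on a circuit, then
$\Delta\geq j$ on all its edges, so the sequences $x|I_j$ of neighboring
vertices are related by $\to_{\ell_j}$ in one of the two directions. By
Lemma 3 the circuit cannot have odd length at most $\ell_j$.

The map $\beta$ is also a good coloring, so $\chr(X)\leq\kappa$. Consider a
coloring with fewer than $\kappa$ colors. By Lemma 2(b), for each $b\in B$
there is a color $\xi_b$ such that the family $\CC_b$ of those $x$ for which
$(x,b)$ has color $\xi_b$ is guessing. There are $b,c\in B$, with $b$
preceding $c$, such that $\xi_b=\xi_c$. Apply Lemmas 2(c) and 1(b) to the
restrictions of the members of $\CC_b$ and $\CC_c$ to
$I_0\cup\cdots\cup I_{\Delta(b,c)}$, merging them one interval after the
other. We get $x\in\CC_b$ and $y\in\CC_c$ with $x|I_j\to_{\ell_j}y|I_j$ for
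all $j\leq\Delta(b,c)$. So $(x,b)$ and $(y,c)$ are joined and have the same
color. \eop

\stmt{Theorem 1}{Let $f:\omega\to\omega$ and $\aleph_1\leq\kappa\leq\cont$.
There is an $f$-slow graph of chromatic number $\kappa$ whose size is $\kappa$
if $\kappa\geq\aleph_2$, and at most $\min(\aleph_2,\mathfrak d)$ if
$\kappa=\aleph_1$. In the latter case size $\aleph_1$ is also possible if
there is a club guessing sequence on $\omega_1$. All these graphs can be taken
to be layered.}

\pf We use Lemmas 2(a), 4, and 5. For regular $\kappa\geq\aleph_2$ take
$\theta=\kappa$. For $\kappa=\aleph_1$ take $\theta=\omega_2$ or
$\theta=\omega_1$, noting that a club guessing sequence on $\omega_1$ is a
guessing family of size $\aleph_1$. For singular $\kappa$ take the disjoint
union of the graphs obtained for the regular cardinals in
$[\aleph_2,\kappa)$. \eop

\section{The finite subgraphs of graphs of size $\aleph_1$}

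If $C\subseteq\omega_1$ is a club and $\delta\in C$, we write $\delta^*$ for
the next element of $C$, and call $[\delta,\delta^*)$ a {\em $C$-interval}.
Consider the following principle.

\begin{enumerate}
\item[$(*)$] For any functions
$F_v:[\omega_1]^{<\omega}\to[\omega_1]^{<\omega}$ $(v<\omega_1)$ there is a
club $C\subseteq\omega_1$ such that for every $v$ some finite $s\subseteq C$
satisfies
\[
 F_v(s)\subseteq\bigcup_{\delta\in s}[\delta,\delta^*).
\]
\end{enumerate}

\stmt{Lemma 6}{PFA implies $(*)$. Also, every model of CH has a set generic
extension satisfying $(*)$.}

\pf We use a variant $Q$ of Baumgartner's forcing for adding a club with
finite conditions \cite{baum}. A condition is a finite set of pairwise
disjoint intervals $[\alpha,\gamma]$, $\alpha\leq\gamma<\omega_1$. We let
$q\leq p$ if for each $[\alpha,\gamma]\in p$ there is
$[\alpha,\gamma']\in q$ with $\gamma'\geq\gamma$.

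To see that $Q$ is proper, let $M$ be a countable elementary submodel,
$p\in M$, $\delta=M\cap\omega_1$, and $q\leq p\cup\{[\delta,\delta]\}$. The
intervals of $q$ that begin below $\delta$ also end below $\delta$, so they
form a condition $q_0\in M$. Any dense set in $M$ has an element $r\leq q_0$
in $M$, and $r\cup(q\setminus q_0)$ extends both $r$ and $q$. Thus
$p\cup\{[\delta,\delta]\}$ is $M$-generic.

For each $\gamma<\omega_1$ it is dense that $\gamma$ is covered by an
interval, and that some interval begins above $\gamma$. If a filter meets
these dense sets, then the left endpoints occurring in it form a club $C$, and
each interval occurring in it lies in a $C$-interval. Indeed, for such an
interval $[\alpha,\gamma]$ the open set $(\alpha,\gamma]$ misses $C$, and
these open sets cover $\omega_1\setminus C$.

Given $v$ and a condition $p$ covering $0$, let $s$ be the set of left
endpoints of $p$. Prolong each interval of $p$ so that it covers the finitely
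many points of $F_v(s)$ between it and the next interval (for the last
interval, those above it). The resulting condition has the same left
endpoints, and its intervals cover $F_v(s)$. So one more dense set ensures the
requirement of $(*)$ for $v$. We have used $\aleph_1$ dense sets in all, so
PFA implies $(*)$.

Over a model of CH, a countable support iteration of length $\omega_2$ of
proper forcings of size $\aleph_1$ is proper and $\aleph_2$-c.c., and each
subset of $\omega_1$ in the extension appears at an intermediate stage
\cite[Chapter III]{proper}. Iterate $Q$ in this way. Any sequence
$(F_v:v<\omega_1)$ appears at some stage, and the next generic club works for
it. \eop

We now define the classes of finite graphs. A {\em pattern of length $n$} is a
triple $e=(a,a',m)$ such that $a$, $a'$ are $n$-element subsets of
$\{0,\dots,2n-1\}$, the set $a\cap a'$ is an initial segment of both, and
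$|a\cap a'|\leq m<n$. For each $n\geq1$ there are finitely many patterns of
length $n$, and at least one. Fix $e$ and put $k=|a\cap a'|$.

Let $L$ be a set of ordinals and $t\in[L]^n$. The {\em root} of $(L,t)$ is
$L\cap t_k$. Its {\em pieces} are the sets $L\cap[t_i,t_{i+1})$ for
$k\leq i<n$, where $t_n=\infty$. We say that $(L,t)$ and $(L',t')$ are
{\em in position $e$} if
\begin{enumerate}
\item[(1)] there is an order isomorphism $L\to L'$ taking $t$ to $t'$;
\item[(2)] the pair $(t,t')$ is order isomorphic to $(a,a')$;
\item[(3)] the two roots are equal;
\item[(4)] if $u$ is a piece of $(L,t)$ and $u'$ is a piece of $(L',t')$, then
$u<u'$ or $u'<u$.
\end{enumerate}
In this case $L\cup L'$ consists of the root followed by the pieces, in the
order that $e$ prescribes for their first elements.

A {\em structure} is a triple $H=(L,E,T)$ where $L$ is a set of ordinals, $E$
is a graph on $L$, and $T\subseteq[L]^n$. The elements of $T$ are called
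{\em marked}. An {\em embedding} is a strictly increasing map that takes edges
to edges and marked sets to marked sets. Suppose that $t\in T$, that $(L,t)$
and $(L',t')$ are in position $e$, and that $(L',E',T')$ is the copy of $H$ on
$L'$. Then we put
\[
 H*t=\bigl(L\cup L',\ E\cup E'\cup\{\{t_m,t'_m\}\},\ T\cup T'\bigr).
\]
Up to isomorphism this depends only on $H$ and $t$. If $\varphi$ embeds $H$
into $K$, then it maps the root into the root and each piece into the
corresponding piece, so $H*t$ embeds into $K*\varphi[t]$.

Let $H_0$ be the structure with $n$ points, no edges, and one marked set. Let
$\KK_e$ be the class of structures obtained from $H_0$ by finitely many
operations $H\mapsto H*t$. The graphs $(L,E)$ of these structures are the
{\em graphs of $\KK_e$}.

\stmt{Lemma 7}{Let $\kappa=\kappa^{<\kappa}$ be infinite. There is a
$<\kappa$-closed forcing of size at most $\kappa^+$ adding a graph $Y$ which
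has no good coloring with $\kappa$ colors, and each finite subgraph of which
is isomorphic to a subgraph of a graph of $\KK_e$. Consequently the graphs of
$\KK_e$ have unbounded chromatic numbers.}

\pf Let $P$ consist of the structures $(L,E,T)$ with
$L\in[\kappa^+]^{<\kappa}$ whose restrictions to finite sets all embed into
members of $\KK_e$. A stronger condition is one that is larger in each
coordinate. Then $P$ is $<\kappa$-closed and has size $\kappa^+$. Let $Y$ be
the union of the graphs $(L,E)$ in the generic filter. Its finite subgraphs
are as required. It suffices to show that some condition forces that $Y$ has
no good coloring into $\kappa$, as we can then force below that condition.

Otherwise there is a name $\dot c$ forced by every condition to be such a
coloring. For each $t\in[\kappa^+]^n$ with $t_i=i$ for $i<k$, choose a
condition $p_t=(L_t,E_t,T_t)$ with $t\in T_t$ that forces a value
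$\dot c(t_m)=\xi_t$. Let $\gamma(t)$ consist of the root of $(L_t,t)$, the
isomorphism type of $(p_t,t)$, and $\xi_t$. We use Lemma 1 with
$\theta=\kappa^+$, the blocks being the nonempty sets of size less than
$\kappa$. Let $\sigma(t)$ be the string of pieces of $(L_t,t)$, and let
$A_\gamma=\{\sigma(t):\gamma(t)=\gamma\}$.

We claim that some $A_\gamma$ is large. If not, let $D_\gamma$ be a club
separating no member of $A_\gamma$. For each $\alpha<\kappa^+$ at most
$\kappa$ values $\gamma$ have their root included in $\alpha$. By diagonal
intersection there is a club $D$ such that $\delta\in D_\gamma$ whenever
$\delta\in D$ and the root of $\gamma$ is bounded below $\delta$. Choose $t$
so that $t_k,\dots,t_{n-1}$ are elements of $D$ of cofinality $\kappa$. For
$k\leq i<n$ the set $L_t\cap t_i$ is bounded below $t_i$. Therefore these
$t_i$ belong to $D_{\gamma(t)}$ and show that it separates $\sigma(t)$, a
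contradiction.

By Lemma 1(b) there are $t$, $t'$ with $\gamma(t)=\gamma(t')$ such that
$(L_t,t)$ and $(L_{t'},t')$ are in position $e$. Let $q$ be the union of $p_t$
and $p_{t'}$ with the edge $\{t_m,t'_m\}$ added. Each finite restriction of
$q$ embeds into $H*t$ for a finite restriction $H$ of $p_t$ containing $t$,
and hence into a member of $\KK_e$. So $q$ is a condition, and it forces that
the two ends of an edge have the same color. This contradiction proves the
first statement.

Now take $\kappa=\omega$. If all graphs of $\KK_e$ were $r$-colorable for some
finite $r$, then so would be $Y$, by the de Bruijn--Erd\H os theorem applied
in the extension. \eop

The following lemma, which holds in ZFC, turns the absence of one finite graph
into a finite witness for each $n$-element set.

\stmt{Lemma 8}{Let $X$ be a graph on $\omega_1$ that omits some graph of
$\KK_e$. Then one can assign to each $t\in[\omega_1]^n$ a natural number
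$j_e(t)$ and a finite set $W_e(t)$, $t\subseteq W_e(t)\subseteq\omega_1$, with
the following property. If $j_e(t)=j_e(t')$, and $(W_e(t),t)$ and
$(W_e(t'),t')$ are in position $e$, then $\{t_m,t'_m\}\notin X$.}

\pf Let the omitted graph be that of $H_N$, where $H_{j+1}=H_j*t^j$ for $j<N$.
We define $T_N\supseteq T_{N-1}\supseteq\cdots\supseteq T_0$ so that
\[
 H_j\mbox{ does not embed into }(\omega_1,X,T_j).
\]
Let $T_N=[\omega_1]^n$. Obtain $T_j$ from $T_{j+1}$ by removing $\varphi[t^j]$
for every embedding $\varphi$ of $H_j$ into $(\omega_1,X,T_{j+1})$. An
embedding of $H_j$ into $(\omega_1,X,T_j)$ would be one of these $\varphi$,
and would map the marked set $t^j$ to a removed set. So there is none.

As $H_0$ does not embed into $(\omega_1,X,T_0)$, we have $T_0=\emptyset$.
Given $t$, let $j_e(t)$ be the $j$ with $t\in T_{j+1}\setminus T_j$, and let
$W_e(t)$ be the range of an embedding of $H_j$ that caused the removal of $t$.
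Suppose that $t$, $t'$ are as in the statement, with common value $j$, and
that $\{t_m,t'_m\}\in X$. Then the two embeddings together embed
$H_j*t^j=H_{j+1}$ into $(\omega_1,X,T_{j+1})$, which is impossible. \eop

\stmt{Theorem 2}{Assume $(*)$. If $X$ is a graph of size and chromatic number
$\aleph_1$, then for some pattern $e$ all graphs of $\KK_e$ occur as subgraphs
of $X$.}

\pf Let $X$ be a graph on $\omega_1$ for which there is no such $e$. We shall
color it with countably many colors. Lemma 8 applies to every pattern. For
$v<\omega_1$ and finite $s\subseteq\omega_1$ put
\[
 F_v(s)=\bigcup\bigl\{W_e(s\cup\{v\}):
        e\mbox{ is a pattern of length }|s\cup\{v\}|\bigr\}.
\]
This is a finite set including $s\cup\{v\}$. Let the club $C$ and the sets
$s_v\subseteq C$ be given by $(*)$, and write $t^v=s_v\cup\{v\}$ and
$S_v=F_v(s_v)$. Then
\begin{enumerate}
\item[(5)] a $C$-interval meets $S_v$ iff its left endpoint is in $s_v$.
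\end{enumerate}

For $\delta\in C$ fix distinct reals $\rho_\delta\in2^\omega$ and injections
$g_\delta:\delta^*\to\omega$. Enumerate $s_v$ as
$\delta^v_0<\cdots<\delta^v_{q-1}$. The color of $v$ consists of the following
data:
\begin{enumerate}
\item[(a)] the isomorphism type of the ordered set $S_v$ with the point $v$
and the subsets $s_v$ and $W_e(t^v)$ distinguished, together with the numbers
$j_e(t^v)$, for all patterns $e$ of length $|t^v|$;
\item[(b)] the sequence of sets $g_\delta[S_v\cap\delta^*]$ for
$\delta=\delta^v_0,\dots,\delta^v_{q-1}$;
\item[(c)] the sequence of restrictions $\rho_\delta|h$ for
$\delta=\delta^v_0,\dots,\delta^v_{q-1}$, where $h$ is least such that these
are distinct.
\end{enumerate}
There are countably many colors. Let $v\neq w$ have the same color. We show
that they are not joined.

If $\delta=\delta^v_i=\delta^w_{i'}$, then $i=i'$ by (c), and so
$S_v\cap\delta^*=S_w\cap\delta^*$ by (b). Let $R$ be this common set for the
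largest $\delta\in s_v\cap s_w$, and let $R=\emptyset$ if there is no such
$\delta$. Then $R$ is an initial segment of both $S_v$ and $S_w$, and by (5)
\begin{enumerate}
\item[(6)] no $C$-interval meets both $S_v\setminus R$ and $S_w\setminus R$.
\end{enumerate}
The order isomorphism $\pi:S_v\to S_w$ fixes $R$ pointwise. By (a) it takes
$v$ to $w$ and $t^v$ to $t^w$. Hence $v\notin R$, and
$t^v\cap t^w=t^v\cap R=t^w\cap R$ is an initial segment of both $t^v$ and
$t^w$. If its size is $k$, then $v=t^v_m$ and $w=t^w_m$ for some $m\geq k$. So
there is a pattern $e=(a,a',m)$ with $(a,a')$ order isomorphic to
$(t^v,t^w)$.

We check that $(W_e(t^v),t^v)$ and $(W_e(t^w),t^w)$ are in position $e$.
Condition (1) follows from (a), and (2) from the choice of $e$. By (5) and the
definition of $R$, the least element of $S_v\setminus R$ belongs to $s_v$, so
it is $t^v_k$. The same holds for $w$. The two roots are therefore
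$W_e(t^v)\cap R$ and $W_e(t^w)\cap R$, and they are equal because $\pi$ fixes
$R$. This is (3).

For (4), let $z\in S_v\cap[t^v_i,t^v_{i+1})$. By (5) the left endpoint of the
$C$-interval containing $z$ is in $t^v$, so it is at most $t^v_i$. Thus $z$
and $t^v_i$ lie in the same $C$-interval. Consequently every piece of
$(W_e(t^v),t^v)$ is a subset of $S_v\setminus R$ lying in a single
$C$-interval, and similarly for $w$. Now (4) follows from (6).

Since $j_e(t^v)=j_e(t^w)$, Lemma 8 shows that $\{v,w\}\notin X$. \eop

Enumerate the patterns effectively as $e_0,e_1,\dots$. Let $f_*(r)$ be the
least $N$ such that for each $i\leq r$ some graph of $\KK_{e_i}$ with at most
$N$ vertices is not $r$-colorable. This exists by Lemma 7. The function $f_*$
is computable: the operation $H\mapsto H*t$ increases size, so the members of
$\KK_e$ of a given size can be listed.

\stmt{Theorem 3}{Assume $(*)$. Every graph of size and chromatic number
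$\aleph_1$ has, for all sufficiently large $r$, a subgraph on at most $f_*(r)$
vertices which is not $r$-colorable. Hence the statement that for every $f$
there is an $f$-slow graph of size and chromatic number $\aleph_1$ is false
under PFA. If ZFC is consistent, this statement is independent of ZFC.}

\pf If Theorem 2 gives the pattern $e_i$, then every $r\geq i$ works. The rest
follows from Lemma 6, and from Theorem 1 under CH. \eop

We turn to the bound $\cont$ on the chromatic number. Part (a) below is the
argument of \cite[Lemmas 8 and 9]{ks05}.

\stmt{Lemma 9}{Let $c\in\omega^\omega$ be a Cohen real over $V$.

(a) In $V[c]$ every $c$-slow graph has chromatic number at most $\cont$.

(b) If $(*)$ holds in $V$, then it holds in $V[c]$.}

\pf (a) Let $Y$ be a $c$-slow graph on an ordinal, with name $\dot Y$. For
$n<\omega$ let $Z_n\in V$ be the set of pairs that $c|n$ forces into $\dot Y$,
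so that $Y=\bigcup_n Z_n$. Suppose that the finite subgraphs of some $Z_n$
have unbounded chromatic numbers. Let $g(r)$ be the least size of a subgraph
of $Z_n$ that is not $r$-colorable. Then $g\in V$ and $c(r)<g(r)$ for all
$r\geq2$, contrary to genericity. So each $Z_n$ has a finite good coloring,
and the product of these is a good coloring of $Y$.

(b) Given names $\dot F_v$, define in $V$, for each $v$ and each Cohen
condition $p$, a function $F_{v,p}$ by letting $F_{v,p}(s)$ be a value that
some extension of $p$ forces for $\dot F_v(s)$. Let $C$ witness $(*)$ for
these $\aleph_1$ functions. For every $v$, each $p$ has an extension forcing
that $C$ works for $\dot F_v$. So $C$ works in $V[c]$. \eop

\stmt{Theorem 4}{It is consistent, relative to ZFC, that for some
$f:\omega\to\omega$ the following holds for all uncountable cardinals
$\kappa$, $\lambda$. An $f$-slow graph of chromatic number $\kappa$ and size
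$\lambda$ exists if and only if $\kappa\leq\cont$ and
$\lambda\geq\max(\kappa,\aleph_2)$.}

\pf Add a Cohen real $c$ to a model of $(*)$ and let $f=\max(c,f_*)$. The
conditions are necessary by Lemma 9 and Theorem 3. They are sufficient by
Theorem 1, as we may add isolated vertices. \eop

\section{Taylor's conjecture}

Say that a graph $X$ has the {\em Taylor property} if there are graphs $Y$ of
arbitrarily large chromatic number such that each finite subgraph of $Y$ is
isomorphic to a subgraph of $X$.

\stmt{Theorem 5}{Let $X$ be a layered graph. If each finite subgraph of $Y$ is
isomorphic to a subgraph of $X$, then $\chr(Y)\leq\cont$. Therefore Taylor's
conjecture is false. It fails for a graph of size and chromatic number
$\cont$, and for a graph of chromatic number $\aleph_1$ and size at most
$\min(\aleph_2,\mathfrak d)$.}

\pf Let $U$ be the vertex set of $Y$. For $j<\omega$ and an odd circuit of $Y$
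of length at most $\ell_j$, consider the maps $\beta:U\to2^\omega$ for which
$\beta(v)|j$ is not constant on that circuit. They form a closed subset of the
compact space $(2^\omega)^U$. The finite subgraphs of $Y$ are layered, so any
finitely many of these closed sets intersect. Take $\beta$ in all of them. As
$\ell_j\to\infty$, no set $\beta^{-1}(b)$ contains an odd circuit. So $U$ is
the union of $\cont$ sets inducing bipartite graphs, and $\chr(Y)\leq\cont$.
The counterexamples are supplied by Theorem 1. \eop

The graphs of \cite{ks05} and \cite{lh} are layered too, for a suitable
sequence $(\ell_j)$: they are unions of forests $X_0,X_1,\dots$, and one lets
$v\mapsto\beta(v)(n)$ be a good 2-coloring of $X_n$. So the compactness
argument above also refutes the conjecture from the theorem of \cite{lh}, with
a graph of chromatic number $\aleph_1$ and size $2^{\aleph_1}$.

Let $\tau$ be the least cardinal such that all graphs of chromatic number at
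least $\tau$ have the Taylor property. Theorem 5 gives $\tau\geq(\cont)^+$.
This is the best lower bound provable in ZFC, since in the model of
\cite[Theorem 4]{ks05} GCH holds and $\tau\leq\aleph_2$. The bound $\aleph_2$
on the size of a counterexample is best possible as well.

\stmt{Theorem 6}{It is consistent, relative to ZFC, that every graph of size
and chromatic number $\aleph_1$ has the Taylor property. This can hold
together with the statement of Theorem 4.}

\pf Note first that if a graph has no good coloring with $\kappa\geq\aleph_0$
colors, then it has none after a forcing of size at most $\kappa$. Indeed,
given a name for such a coloring, one could color each vertex by a condition
deciding its color together with the decided value.

Start with GCH. For each ordinal $\alpha$ let
$\mu_\alpha=\aleph_1+\sup_{\eta<\alpha}\kappa_\eta$ and
$\kappa_\alpha=\mu_\alpha^{+++}$. Assign patterns $e(\alpha)$ so that each
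pattern is used for a proper class of $\alpha$. Let $P_\alpha$ be the forcing
of Lemma 7 for $\kappa_\alpha$ and $e(\alpha)$, adding the graph $Y_\alpha$.
Force with the product of all $P_\alpha$, allowing arbitrary sets as supports.
For every $\alpha$ the product below $\alpha$ has size at most
$\mu_\alpha^+$, and the product from $\alpha$ on is $<\kappa_\alpha$-closed.
Easton's argument \cite[Chapter 15]{jech} therefore shows that the extension
satisfies ZFC, and by closure it satisfies CH.

The product above $\alpha$ adds no subsets of $\kappa_\alpha^+$, and so, up to
equivalence, no $P_\alpha$-names for colorings of $Y_\alpha$. The product
below $\alpha$ has size less than $\kappa_\alpha$. Hence $Y_\alpha$ has no
good coloring with $\kappa_\alpha$ colors in the full extension.

Now force $(*)$ by Lemma 6, and then add a Cohen real. This is a set forcing,
so for all large $\alpha$ the graph $Y_\alpha$ still has no good coloring with
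$\kappa_\alpha$ colors. In the final model $(*)$ holds by Lemma 9, and so does
the statement of Theorem 4. If $X$ has size and chromatic number $\aleph_1$,
take $e$ as in Theorem 2. The graphs $Y_\alpha$ with $e(\alpha)=e$ show that
$X$ has the Taylor property. \eop

Two questions are not settled here. We do not know if ZFC alone gives a
function $f$ such that every $f$-slow graph has chromatic number at most
$\cont$, or if it proves $\tau=(\cont)^+$. Both statements are consistent, by
Lemma 9 and by the remark preceding Theorem 6.

\end{document}
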